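\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Negatively curved metrics and finite covers]{Negatively curved metrics on $3$-manifolds are connected in finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two negatively curved metrics on a closed $3$-manifold are joined by a path of negatively curved metrics after lifting to a finite cover. One cover serves all metrics with a given pinching constant. Moreover, every family of negatively curved metrics parametrized by a closed manifold becomes null-homotopic in a finite cover. Up to finite covers, this gives the connectedness predicted by the Chow--Hamilton conjecture on the cross curvature flow, and the negatively curved case of a conjecture of Humbert and Tao. The proof uses no flow. It replaces one metric by the other piece by piece, along a quasiconvex hierarchy, and a conformal factor supported in a wide collar keeps the curvature negative.
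\end{abstract}

\maketitle

\section{Introduction}

\subsection{The space of negatively curved metrics}
Let $\Sigma$ be a closed connected manifold and let $\cN(\Sigma)$ be the space of smooth metrics of negative sectional curvature on $\Sigma$, with the $C^\infty$ topology. Given a finite cover $\widehat\Sigma\to\Sigma$, we write $\widehat g\in\cN(\widehat\Sigma)$ for the lift of $g\in\cN(\Sigma)$.

Burns and Katok asked whether $\cN(\Sigma)$ is connected \cite[Question 7.1]{BK}. For surfaces, the Ricci flow shows that it is \cite{Ham}. In dimension at least $10$, Farrell and Ontaneda showed that it has infinitely many components whenever it is not empty \cite{FO10}. In dimension three the question is open. Our main result answers it after passing to a finite cover.

\begin{thm}\label{thm:conn}
Let $\Sigma$ be a closed connected $3$-manifold and let $g,g'\in\cN(\Sigma)$. There exists a finite cover $\widehat\Sigma\to\Sigma$ on which $\widehat g$ and $\widehat g'$ are joined by a smooth path of negatively curved metrics.
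\end{thm}

By Perelman's work \cite{Per}, a closed negatively curved $3$-manifold carries a hyperbolic metric. The hyperbolic metrics form a connected \cite{GMT}, and in fact contractible \cite{Gab}, space. The problem is therefore to deform a given metric to a hyperbolic one without losing the sign of the curvature. Chow and Hamilton \cite{CH} conjectured that their cross curvature flow does so. This was proved near a hyperbolic metric by Knopf and Young \cite{KY}, and by Andrews, Chen, Fang and McCoy \cite{ACFM} for metrics which embed locally as convex spacelike hypersurfaces of Minkowski space. Theorem~\ref{thm:conn} makes no assumption on the metrics.

The same problem arises in the study of the Ruelle zeta function at zero. Building on \cite{CDDP}, Humbert and Tao computed its order of vanishing on an open dense subset of the component of Anosov metrics that contains a hyperbolic $3$-metric \cite[Corollary 1.2]{HT}. They conjectured that there is no other component \cite[Conjecture 2]{HT}, and pointed out that this is unknown even in negative curvature. By Theorem~\ref{thm:conn}, every negatively curved metric has a lift in the component to which their result applies.

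The closest earlier result we know of is due to Farrell and Ontaneda. In dimension greater than $10$, they used pseudoisotopy theory to join certain specially constructed metrics to a hyperbolic metric in a finite cover, see \cite[Theorem 11]{FO04} and the discussion there.

\subsection{Families and pinched metrics}
Theorem~\ref{thm:conn} is the simplest case of a statement about families.

\begin{thm}\label{thm:fam}
Let $\Sigma$ be a closed connected $3$-manifold, let $B$ be a closed manifold, and let $B\to\cN(\Sigma)$ be a continuous map. There exists a finite cover $\widehat\Sigma\to\Sigma$ such that the induced map $B\to\cN(\widehat\Sigma)$ is homotopic to a constant map whose value is a hyperbolic metric.
\end{thm}

In particular, the direct limit of $\pi_k(\cN(\widehat\Sigma))$ over all finite covers is trivial for every $k\geq0$. For connectedness, the cover can be chosen to depend only on the pinching.

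\begin{cor}\label{cor:pinch}
Let $\Sigma$ be a closed connected hyperbolic $3$-manifold and let $\kappa\geq1$. There exists a finite cover $\widehat\Sigma\to\Sigma$ such that all metrics on $\Sigma$ with sectional curvature in $[-\kappa,-1]$ lift to the same path component of $\cN(\widehat\Sigma)$.
\end{cor}

\subsection{Further questions}
We do not prove the conjectures of \cite{CH} and \cite{HT} as they are stated. The finite cover is essential to our method: the conformal factors below need wide embedded collars, and $\Sigma$ itself need not contain any. The method also uses the sign of the curvature in these collars, so it does not apply to Anosov metrics with regions of positive curvature. It remains to decide whether $\cN(\Sigma)$ itself is connected, and whether every Anosov metric is connected to a negatively curved one, even in a finite cover. For a special case of the latter question on surfaces, see \cite{GR}.

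\subsection{Structure of the paper}
In \S\ref{sec:prelim}, we collect the facts we need on convex domains, quasiconvex subgroups and surfaces in products. The dimension is used only there, in Proposition~\ref{prop:groups} and Lemma~\ref{lem:height}. The rest of the argument has three parts.
\begin{itemize}
\item In \S\ref{sec:conf}, we show that an arbitrary metric in a shell between two convex boundaries becomes negatively curved after a conformal change. The change is trivial outside a wide collar.
\item In \S\ref{sec:patch}, we prove the key step, Proposition~\ref{prop:patch}. Suppose that two metrics differ only on a family of convex patches, and that they can be joined on each patch when its boundary is free to move. Then they can be joined in a finite cover.
\item In \S\ref{sec:proof}, we apply this step inductively along a filling family of quasi-Fuchsian surfaces. The induction always compares the same two metrics, so the collars of the surfaces can be fixed before it starts.
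\end{itemize}

Several ingredients come from elsewhere. Interpolation between negatively curved metrics across wide collars goes back to Gromov and Thurston \cite{GT} and to Farrell and Jones \cite{FJ}. For related extension results across a boundary, see \cite{CEG,GB,WZ}. Conformal factors built from a function without critical points were used to produce negative curvature by Yuan \cite{Yuan}. The role of pseudoisotopies of the ends was discovered in \cite{FO10}, and the use of hierarchies in finite covers follows Wise and Agol, see \cite{Agol}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Convex domains}
Passing to a double cover, we assume that $\Sigma$ is oriented. We fix a hyperbolic metric $g_0$ on $\Sigma$. Let $X$ be the universal cover, $\Gamma$ the deck group, and $d_0$ the distance of $g_0$ on $X$.

We fix a closed manifold $B$. For Theorem~\ref{thm:conn}, the reader may take $B$ to be a point. Metrics, functions and submanifolds are smooth families indexed by $\beta\in B$, and we omit $\beta$ from the notation. Geometric conditions are required for every $\beta$, while constants and groups do not depend on $\beta$. The words \emph{closed}, \emph{cocompact} and \emph{locally finite} refer to the total space of a family in $B\times X$. An $H$-cocompact set is understood to be closed and $H$-invariant.

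For a subgroup $H\subset\Gamma$, an \emph{$H$-metric} is an $H$-invariant metric $h$ on $X$ such that, for some $\Lambda\geq1$,
\begin{equation}\label{eq:bounds}
\Lambda^{-1}g_0\leq h\leq\Lambda g_0,\qquad -\Lambda\leq\sec_h\leq-\Lambda^{-1}.
\end{equation}
A \emph{domain} is a connected $3$-dimensional submanifold of $X$, closed as a subset, with smooth and possibly empty boundary. It is \emph{strictly convex} if the second fundamental form of its boundary is positive definite for the outward normal.

Let $C$ be a strictly convex domain for a metric satisfying \eqref{eq:bounds}. We write $d_C$ for the distance to $C$ and $N_r(C)=\{d_C\leq r\}$. The following facts are standard. The domain $C$ is geodesically convex, and the normal exponential map identifies $X\setminus\Int C$ with $\partial C\times[0,\infty)$. The function $d_C$ is convex on $X$ and smooth on $X\setminus\Int C$. The domains $N_r(C)$ are strictly convex, and $d_C^2$ has positive definite Hessian on $X\setminus C$.

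\begin{lem}\label{lem:angle}
For every $\delta>0$ and $\Lambda\geq1$ there is $\rho>0$ with the following property. Let $K$ and $V$ be strictly convex domains for a metric satisfying \eqref{eq:bounds}, with $K\cap V\neq\emptyset$. Then $\langle\nabla d_K,\nabla d_V\rangle>0$ at every point where $d_K\geq\rho$ and $d_V\geq\delta$.
\end{lem}
\begin{proof}
Let $x$ be such a point, let $z\in K\cap V$, and let $y$ be the point of $K$ nearest to $x$. The triangle $xyz$ has angle at least $\pi/2$ at $y$, unless $y=z$. By comparison with the plane of curvature $-\Lambda^{-1}$, its angle at $x$ is at most the angle of parallelism $\Pi(d_K(x))$, where $\sin\Pi(d)=1/\cosh(d/\sqrt\Lambda)$. Thus $\nabla d_K(x)$ makes an angle at most $\Pi(\rho)$ with the direction pointing away from $z$. In the same way, $\nabla d_V(x)$ makes an angle at most $\Pi(\delta)<\pi/2$ with that direction. Choose $\rho$ such that $\Pi(\rho)+\Pi(\delta)<\pi/2$.
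\end{proof}

\subsection{Quasiconvex subgroups}
A subgroup of $\Gamma$ is \emph{quasiconvex} if its orbits are quasiconvex in $(X,g_0)$. This holds when it acts cocompactly on a domain which is convex for a metric satisfying \eqref{eq:bounds}. Quasiconvexity passes to subgroups of finite index and to finite intersections. We also recall that the intersection of an $H$-cocompact set and a $G$-cocompact set is $(H\cap G)$-cocompact, because $\Gamma$ acts properly.

\begin{prop}[Kahn--Markovic, Bergeron--Wise, Agol]\label{prop:groups}
\leavevmode
\begin{enumerate}
\item There are finitely many quasi-Fuchsian closed surface subgroups of $\Gamma$ such that any two distinct points of $\partial_\infty X$ are separated by a $\Gamma$-translate of the limit circle of one of them.
\item Every quasiconvex subgroup of $\Gamma$ is an intersection of subgroups of finite index.
\end{enumerate}
\end{prop}

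For (1), every pair of points is separated by some such circle, by \cite{KM} and \cite[Corollary 5.2]{BW}. Finitely many subgroups suffice, since separation is an open condition and $\Gamma$ acts cocompactly on pairs of distinct points. Part (2) follows from \cite[Theorem 5.3]{BW} and \cite[Corollary 1.2]{Agol}. We use it in the following form.

\begin{lem}\label{lem:sep}
Let $G$ be quasiconvex and let $Y\subset X$ be a fixed $G$-cocompact set. There is a normal subgroup $\Gamma'\subset\Gamma$ of finite index such that $\gamma Y\cap Y=\emptyset$ for all $\gamma\in\Gamma'\setminus G$. If $H'$ has finite index in a quasiconvex subgroup $H''$, one may also require that $\Gamma'\cap H''\subset H'$.
\end{lem}
\begin{proof}
The elements $\gamma\notin G$ with $\gamma Y\cap Y\neq\emptyset$ form finitely many double cosets of $G$. Choose a subgroup of finite index which contains $G$ and omits a representative of each. Choose another which contains $H'$ and omits a representative of each nontrivial coset of $H'$ in $H''$. Let $\Gamma'$ be the normal core of their intersection.
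\end{proof}

\subsection{Cores}
Let $H$ be quasiconvex. A \emph{core} of an $H$-metric is an $H$-cocompact strictly convex domain. If $H$ has finite index in $\Gamma$, the only core is $X$.

\begin{lem}\label{lem:core}
Let $H$ be quasiconvex, let $O\subset X$ be a closed ball, and let $\Lambda\geq1$. There is $r>0$ such that, for every subgroup $H_1\subset H$ of finite index, every $H_1$-metric satisfying \eqref{eq:bounds} has a core $K$ with
\[
HO\subset K\subset\{d_0(\cdot,HO)\leq r\}.
\]
\end{lem}
\begin{proof}
Put $\ell=d_0(\cdot,HO)$ and first fix $\beta$. By the Morse lemma, $HO$ is quasiconvex for the given metric, with a constant depending only on $H,O,\Lambda$. In a pinched Hadamard manifold, the closed convex hull of a quasiconvex set stays within a distance of the set which depends only on the quasiconvexity constant and the pinching \cite[Proposition 2.5.4]{Bow}. The squared distance to the hull is strictly convex outside the hull. Greene--Wu smoothing \cite{GW76} on $H_1\backslash X$ therefore gives a core $K_\beta$ containing the hull and within distance $1$ of it. Thus $HO\subset K_\beta\subset\{\ell<r_1\}$, with $r_1$ depending only on $H,O,\Lambda$. We take $r_1$ so large that $\{\ell\leq r_1\}$ is connected.

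It remains to obtain smooth dependence on $\beta$. The function $f_\beta=d_{K_\beta}^2$ satisfies $\Lambda^{-1}(\ell-r_1)_+^2\leq f_\beta\leq\Lambda\ell^2$. Hence there are $c$ and $r$, depending only on $r_1$ and $\Lambda$, such that
\[
f_\beta\leq c-1\ \text{ on }\{\ell\leq r_1\},\qquad f_\beta\geq c+1\ \text{ on }\{\ell\geq r\}.
\]
On the cocompact set $\{r_1\leq\ell\leq r\}$, the Hessian of $f_\beta$ remains positive definite for nearby values of the parameter. Averaging finitely many $f_\beta$ with a partition of unity on $B$, we get a family $f$ with the same two bounds and with positive definite Hessian on that set. Let $K$ be the component of $\{f\leq c\}$ containing $\{\ell\leq r_1\}$. The function $\max(f,c-1)$ is locally convex near $K$. Hence $K$ is convex and $c$ is a regular value of $f$ on $K$. So $K$ is a smooth family of cores.
\end{proof}

\begin{lem}\label{lem:trunc}
Let $H$ be quasiconvex, $h$ an $H$-metric, and $V$ an $H$-invariant strictly convex domain. Let $\delta>0$ and let $Z$ be an $H$-cocompact set. Then $h$ has a core which is contained in $N_\delta(V)$ and coincides with $N_\delta(V)$ in a neighborhood of $Z$.
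\end{lem}
\begin{proof}
By Lemma~\ref{lem:core}, there is a core $K$ which contains $Z$ and meets $V$. Let $\mu$ be a smooth convex function with $\mu(s)=|s|$ for $|s|\geq1/4$, and put
\[
f_1=\delta^{-2}d_V^2,\qquad f_2=d_K^2,\qquad f=\tfrac12\big(f_1+f_2+\mu(f_1-f_2)\big).
\]
The function $f$ is convex and $\max(f_1,f_2)\leq f\leq\max(f_1,f_2)+1/4$. Near a point of $\{f=1\}$, either $f$ equals one of the $f_i$, or both $f_i$ are positive. In both cases $f$ is smooth there, with positive definite Hessian. Since $f<1$ on $K\cap V$, the set $\{f\leq1\}$ is a core contained in $N_\delta(V)$. Where $f_2<1/4$, the conditions $f\leq1$ and $f_1\leq1$ are equivalent.
\end{proof}

\subsection{Height functions}\label{sec:height}
Let $H$ be quasiconvex, let $C_a$ be a core of an $H$-metric $a$, and let $P=N_\delta(C_a)$, with distances measured by $a$. Let $C\subset\Int P$ be an $H$-cocompact domain. A \emph{height function} for $C$ is a smooth $H$-invariant function $v:P\setminus\Int C\to[0,\delta]$ which has no critical points, vanishes on $\partial C$, and has the same Taylor series as $d_{C_a}$ along $\partial P$. We extend it by zero to $C$.

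We need two classical facts about a compact connected orientable surface $F$.
\begin{itemize}
\item[(T1)] Let $F'\subset F\times(0,\infty)$ be a properly embedded compact surface with $\partial F'=\partial F\times\{\delta\}$. If its projection to $F$ is a homotopy equivalence, then $F'$ is isotopic to $F\times\{\delta\}$ relative to the boundary. This is \cite[Proposition 3.1]{Wal}, or Alexander's theorem if $F$ is a disc or a sphere.
\item[(T2)] Consider the space of functions on $F\times[0,\delta]$ without critical points which vanish on $F\times\{0\}$ and have the Taylor series of the second coordinate along the rest of the boundary. This space is contractible. Indeed, it is homotopy equivalent to the pseudoisotopy space of $F$ \cite{Cerf}, which is contractible by Hatcher's theorems \cite{Hat76,Hat83}.
\end{itemize}

\begin{lem}\label{lem:height}
Let $C_b\subset C_a$ be a core of a second $H$-metric $b$, and let $(y,\tau)\in\partial C_b\times[0,\infty)$ be its normal coordinates for $b$.
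\begin{enumerate}
\item Height functions for $C_b$ exist, and any two are joined by a smooth path of height functions.
\item Let $A\subset\partial C_b$ be an $H$-cocompact subsurface. Suppose that, for $y$ in a neighborhood of $A$, the point $(y,\tau)$ lies in $P$ exactly when $\tau\leq\delta$, and that $d_{C_a}=\tau$ at these points. Then some height function for $C_b$ equals $\tau$ on $A\times[0,\delta]$.
\end{enumerate}
\end{lem}
\begin{proof}
We first fix $\beta$ and work in $Q=H\backslash X$, keeping the same names for subsets. Put $F=\partial C_b$ and $F'=\partial P\subset F\times(0,\infty)$. For suitable $r_1,r_2$ we have
\[
Q\setminus\Int N_{r_2}(P)\ \subset\ Q\setminus\Int N_{r_1}(C_b)\ \subset\ Q\setminus\Int P\ \subset\ Q\setminus\Int C_b,
\]
where the neighborhood of $P$ is taken for $a$ and that of $C_b$ for $b$. The composite of any two consecutive inclusions is a homotopy equivalence, so each inclusion is one. Hence the projection $p:F'\to F$ is a homotopy equivalence. Arguing on each component, we may assume that $F$ and $F'$ are connected.

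Suppose that $A\neq\emptyset$, and let $F_i$ be the components of $\overline{F\setminus A}$. The map $p$ is a diffeomorphism over a neighborhood of $A$. Every component of $p^{-1}(F_i)$ has a boundary circle, so it maps to $F_i$ with degree $\pm1$. It is therefore onto, and contains all of $p^{-1}(\partial F_i)$. Thus $p^{-1}(F_i)$ is connected and $p$ induces a surjection $\pi_1(p^{-1}(F_i))\to\pi_1(F_i)$ of free groups. In particular $\chi(p^{-1}(F_i))\leq\chi(F_i)$. Since $\chi(F')=\chi(F)$, equality holds for every $i$, and the surjections are isomorphisms.

By (T1), the surface $F'$ is isotopic to $F\times\{\delta\}$ relative to $A\times[0,\infty)$. This also holds if $A=\emptyset$. By uniqueness of collars, we obtain a height function equal to $\tau$ on $A\times[0,\delta]$. By (T2), the space of all such functions is contractible.

As $\beta$ varies, these spaces form a locally trivial bundle over $B$, by isotopy extension. Its fibers are contractible, so it has a section, unique up to homotopy. The fibers are open subsets of affine spaces of functions, so sections and homotopies can be made smooth. This proves (2), and the case $A=\emptyset$ gives (1).
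\end{proof}

\section{Conformal deformations in a collar}\label{sec:conf}
Let $k$ be a metric and $v$ a function without critical points. For a $2$-plane $\sigma$, let $\theta\in[0,1]$ be the squared norm of the projection of $\nabla v/|\nabla v|$ to $\sigma$. Given $\varphi:\RR\to\RR$, the conformal change formula for $\widetilde k=e^{2\varphi(v)}k$ reads
\begin{equation}\label{eq:conf}
-e^{2\varphi}\sec_{\widetilde k}(\sigma)=-\sec_k(\sigma)+\varphi'\tr_\sigma\nabla^2v+|dv|^2\big(\theta\varphi''+(1-\theta)(\varphi')^2\big).
\end{equation}
We call \emph{$\Lambda$-profile} a smooth nondecreasing function $\varphi$ which is constant on $(-\infty,0]$, vanishes on some interval $[R,\infty)$, and satisfies $\varphi''>-\Lambda^{-1}$.

\begin{lem}\label{lem:decay}
Let $h$ satisfy \eqref{eq:bounds}, let $C$ be a strictly convex domain, and let $\varphi$ be a $\Lambda$-profile. Then $e^{2s\varphi(d_C)}h$ is smooth and negatively curved for all $s\in[0,1]$.
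\end{lem}
\begin{proof}
The conformal factor is smooth and is constant on $C$. Outside $C$, the function $d_C$ is convex with unit gradient. The right side of \eqref{eq:conf} is then at least $\Lambda^{-1}+s\theta\varphi''>0$.
\end{proof}

\begin{lem}\label{lem:shell}
In the setting of \S\ref{sec:height}, consider the following data, depending smoothly on $t\in[0,1]$:
\begin{itemize}
\item an $H$-invariant metric $k_t$ on $P$;
\item an $H$-cocompact domain $C_t\subset\Int P$, strictly convex for $k_t$, on which $k_t$ is negatively curved;
\item a height function $v_t$ for $C_t$.
\end{itemize}
For every $\Lambda$, there is a $\Lambda$-profile $\varphi$ such that $e^{2\varphi(v_t)}k_t$ is negatively curved on $P$ for all $t$.
\end{lem}
\begin{proof}
By compactness, there is $L\geq1$ such that, on $P\setminus\Int C_t$ and for all $t$,
\[
\sec_{k_t}\leq L,\qquad \tr_\sigma\nabla^2v_t\geq-L,\qquad |dv_t|^2\geq L^{-1}.
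\]
On $\partial C_t$, strict convexity gives $\tr_\sigma\nabla^2v_t>0$ when $\theta=0$. The same inequality holds when $v_t$ and $\theta$ are small. After increasing $L$, we find $\eta\in(0,\delta)$ such that
\[
\sec_{k_t}<0\quad\text{and}\quad\tr_\sigma\nabla^2v_t\geq-L\theta\qquad\text{on }\{v_t\leq\eta\}\setminus\Int C_t.
\]

Put $M=3L^2$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\eta,\infty)$. Define $p(\tau)=M\chi(\tau)e^{M\tau}$ for $\tau\leq\delta$, so that $p'\geq Mp$ there. Extend $p$ to a smooth nonnegative function with compact support and $p'>-\Lambda^{-1}$. Then $\varphi(\tau)=-\int_\tau^\infty p$ is a $\Lambda$-profile.

On $C_t$ the conformal factor is constant. Where $0<v_t\leq\eta$, the right side of \eqref{eq:conf} is at least
\[
-\sec_{k_t}(\sigma)+\theta p\,(M/L-L)>0.
\]
Where $\eta\leq v_t\leq\delta$, we have $p\geq M$, hence $\min(p',p^2)\geq Mp$. The right side of \eqref{eq:conf} is then at least $-L-Lp+Mp/L=L(2p-1)>0$.
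\end{proof}

As a first application, we build a metric which is a multiple of $g_0$ near a given core and equals $g$ far from it.

\begin{prop}\label{prop:wall}
Let $G$ be quasiconvex, let $g$ be a $G$-metric, and let $W'$ be a core of $g_0$ for $G$, independent of $\beta$. There are a $G$-metric $m$, a constant $\lambda>0$, and cores $U^-\subset\Int U$ of $g$ with $W'\subset U^-$, such that
\[
m=\lambda g_0\ \text{ on }W',\qquad m=g\ \text{ outside }U^-.
\]
Moreover, there is a smooth family of $G$-equivariant diffeomorphisms $\partial W'\to\partial U$.
\end{prop}
\begin{proof}
Take a core $C\supset W'$ of $g$ and put $P=N_1(C)$. Lemma~\ref{lem:height} gives a height function $v$ for $W'$, which we extend by $d_C$ outside $P$. Let $k$ be a $G$-invariant metric equal to $g_0$ on $W'$, and equal to $g$ near $\partial P$ and outside $P$. Let $\Lambda$ be a constant for $g$ in \eqref{eq:bounds}, and let $\varphi$ be given by Lemma~\ref{lem:shell} for these data. Then $m=e^{2\varphi(v)}k$ is negatively curved on $P$, and it is negatively curved outside $P$ by Lemma~\ref{lem:decay}. If $\varphi$ vanishes on $[R,\infty)$, where $R>1$, we take $U^-=N_R(C)$ and $U=N_{R+1}(C)$. The gradient lines of $v$ identify $\partial W'$ with $\partial U$.
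\end{proof}

\section{Changing the metric one patch at a time}\label{sec:patch}

\subsection{Deformations with free boundary}
Let $H$ be quasiconvex. A \emph{convex pair} $(C,k)$ consists of an $H$-cocompact domain $C$ and an $H$-invariant metric $k$ on $X$, such that $k$ is negatively curved on $C$ and $C$ is strictly convex for $k$. Nothing is required of $k$ outside $C$. For two $H$-metrics $h$ and $h'$, we write
\begin{itemize}
\item $h\approx_Hh'$ if there is a smooth path of convex pairs from $(C,h)$ to $(C',h')$, where $C$ and $C'$ are cores of $h$ and $h'$;
\item $h\sim_Hh'$ if $h\approx_{H_1}h'$ for some subgroup $H_1\subset H$ of finite index.
\end{itemize}
A path of convex pairs for $H$ is also one for every subgroup of finite index. If $H$ has finite index in $\Gamma$, all the domains along the path equal $X$. In that case $h\approx_Hh'$ means that $h$ and $h'$ are homotopic in $\cN(H\backslash X)$.

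\begin{lem}\label{lem:equiv}
Let $h$ and $h'$ be $H$-metrics.
\begin{enumerate}
\item Any two cores of $h$ are joined by a smooth path of cores of $h$. Hence $\approx_H$ does not depend on the choice of cores, and $\approx_H$ and $\sim_H$ are equivalence relations.
\item If $h'=\lambda h$ on a core of $h$, with $\lambda>0$ constant, then $h\approx_Hh'$.
\item If $H$ is trivial, then $h\approx_Hh'$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $C$ and $C'$ be cores and put $f_t=(1-t)d_C^2+td_{C'}^2$. Choose $r$ such that $f_t<r^2$ on $C\cup C'$ for all $t$. The sets $\{f_t\leq r^2\}$ form a path of cores from $N_r(C)$ to $N_r(C')$. These are joined to $C$ and $C'$ by parallel domains.

For (2), keep the core fixed and use the metrics $(1-t)h+th'$.

For (3), take coordinates $x$ centered at a point, and a function $u$ equal to $c|x|^2$ near that point. Consider the path formed by the metrics $e^{2su}h$, then $e^{2u}((1-t)h+th')$, then $e^{2(1-s)u}h'$, with $s,t\in[0,1]$. At $x=0$, a factor $e^{2su}$ subtracts $s\tr_\sigma\nabla^2u$ from the curvature of $\sigma$. So for large $c$, all these metrics are negatively curved at $x=0$. A small coordinate ball is then negatively curved and strictly convex for all of them.
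\end{proof}

\subsection{Patch systems}
Let $\Gamma_0\subset\Gamma$ have finite index and let $a,b$ be $\Gamma_0$-metrics. A \emph{patch system} for $(a,b)$ is a $\Gamma_0$-equivariant family $(D_i,V_i)_{i\in I}$, with finitely many orbits, such that:
\begin{enumerate}
\item the sets $D_i$ are closed and locally finite, and $a=b$ outside their union;
\item $V_i$ is a strictly convex domain, $D_i\subset\Int V_i$, and $V_i\cap D_j=\emptyset$ for $j\neq i$;
\item the stabilizer $G_i\subset\Gamma_0$ of $i$ acts cocompactly on $V_i$, and $\partial V_i$ is identified with a surface independent of $\beta$ by a smooth family of $G_i$-equivariant diffeomorphisms.
\end{enumerate}
The metrics $a$ and $b$ agree near $\partial V_i$, so (2) has the same meaning for both. The groups $G_i$ are quasiconvex.

\begin{prop}\label{prop:patch}
Let $(D_i,V_i)_{i\in I}$ be a patch system for $(a,b)$ and let $H\subset\Gamma_0$ be quasiconvex. If $a\sim_{H\cap G_i}b$ for every $i\in I$, then $a\sim_Hb$.
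\end{prop}
\begin{proof}
\emph{Step 1: reduction to one orbit of patches.}
For $J\subset I$, let $h_J$ be equal to $b$ on $\bigcup_{j\in J}D_j$ and to $a$ elsewhere. Near each point, $h_J$ equals $a$ or $b$. Hence all the $h_J$ are smooth and satisfy \eqref{eq:bounds} with the same $\Lambda$, and every $V_i$ is strictly convex for all of them.

Take a core of $b$ for $H$. The indices $i$ for which $D_i$ meets it form a finite union $J_*$ of $H$-orbits, and $h_{J_*}\approx_Hb$ by Lemma~\ref{lem:equiv}(2). Since $h_\emptyset=a$, it suffices to prove that
\begin{equation}\label{eq:goal}
h_J\sim_Hh_{J\cup Hi}\qquad\text{whenever $J$ is $H$-invariant and $i\notin J$.}
\end{equation}

Fix $i$ and write $V=V_i$ and $G=G_i$. Choose $\delta>0$ such that the $2\delta$-neighborhood of $\partial V$ is a tubular neighborhood, meets no $D_j$, and is foliated by strictly convex parallel surfaces. Then $V=N_\delta(V^-)$ for a strictly convex domain $V^-$, and this holds for every $h_J$. Let $O$ be a ball which meets $V^-$ for every $\beta$. Let $\rho$ and $r$ be given by Lemmas~\ref{lem:angle} and~\ref{lem:core}, and put
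\[
Z=\{x\in V: d_0(x,HO)\leq r+\sqrt\Lambda\,\rho\}.
\]
This set is $(H\cap G)$-cocompact and does not depend on $J$.

\smallskip
\emph{Step 2: a deformation inside the patch.}
By assumption, $a\approx_{H'}b$ for some $H'\subset H\cap G$ of finite index. Everything in this step is $H'$-invariant and independent of $J$.

Using property (3) of the patch system, choose an $H'$-cocompact subsurface $A\subset\partial V$ containing $Z\cap\partial V$. Lemma~\ref{lem:trunc} gives a core $C_b\subset V$ of $b$ which coincides with $V$ near $Z\cup A$. It then gives a core $C_a\subset V$ of $a$ which coincides with $V$ near $C_b$. Thus
\[
Z\subset C_b\subset C_a\subset V,\qquad P:=N_\delta(C_a)\subset N_\delta(V).
\]
Near $A$, the domains $C_b$, $C_a$ and $V$ coincide, and $a=b$ on $N_{2\delta}(V)\setminus V^-$. So along a $b$-normal ray starting near $A$, we have $d_{C_a}=d_V=\tau$ for $\tau\leq\delta$. For $\tau>\delta$, the ray lies outside $N_\delta(V)$, hence outside $P$. Lemma~\ref{lem:height}(2) gives a height function $v_*$ for $C_b$ such that
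\begin{equation}\label{eq:tube}
v_*=d_V\quad\text{on }A\times[0,\delta].
\end{equation}

By Lemma~\ref{lem:equiv}(1), there is a path of convex pairs from $(C_a,a)$ to $(C_b,b)$. We move it into $P$. Contracting the normal rays of $C_a$ gives an equivariant embedding $X\to\Int P$ which is the identity near $C_a$. Push the path forward by this embedding. Using a cutoff function equal to $1$ near all the domains, replace its metrics by metrics on $P$ which equal $a$ near $\partial P$. The first metric now equals $a$ on $C_a$, and the last equals $b$ on $C_b$. Add a linear segment of metrics at each end, keeping the domain fixed. We obtain a path $(C_t,k_t)$, with $C_t\subset\Int P$ negatively curved and strictly convex for $k_t$, such that $k_t=a$ near $\partial P$ and
\begin{equation}\label{eq:ends}
(C_0,k_0)=(C_a,a),\qquad C_1=C_b,\qquad k_1=b\ \text{ on }C_b\cup(P\setminus V).
\end{equation}
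For the last condition, we take $k_1=\chi b+(1-\chi)a$ with $\chi=1$ on $C_b$ and $\chi=0$ near $\partial P$, and use that $a=b$ on $P\setminus V$.

By isotopy extension, $C_t=\psi_t(C_a)$ for an isotopy $\psi_t$ of $P$ which starts at the identity and is the identity near $\partial P$. Then $v_t=d_{C_a}\circ\psi_t^{-1}$ is a height function for $C_t$. By Lemma~\ref{lem:height}(1), we may add a final segment along which only the height function moves, and so arrange that $v_1=v_*$. Let $\varphi$ be the $\Lambda$-profile given by Lemma~\ref{lem:shell} for $(k_t,C_t,v_t)$. Choose $R>\delta$ such that $\varphi$ vanishes on $[R,\infty)$.

\smallskip
\emph{Step 3: inserting the deformation.}
Let $V^+$ be a $G$-cocompact set, independent of $\beta$, which contains $N_{R+1}(V)$ for every metric $h_J$. By Lemma~\ref{lem:sep}, there is a normal subgroup $H_1\subset H$ of finite index such that
\[
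H_1\cap G\subset H',\qquad \gamma V^+\cap V^+=\emptyset\quad\text{for }\gamma\in H_1\setminus G.
\]
We will prove that
\begin{equation}\label{eq:flip}
h:=h_J\ \approx_{H_1}\ h':=h_{J\cup H_1i}\qquad\text{whenever $J$ is $H_1$-invariant and $i\notin J$.}
\end{equation}
Since $H_1$ is normal in $H$, translating by elements of $H$ gives the same statement for every index in $Hi$. As $Hi$ is a finite union of $H_1$-orbits, \eqref{eq:goal} follows.

Note that $h=a$ on $N_{2\delta}(V)$, so $C_a$ is strictly convex for $h$. Measuring distances by $h$, we define on $V^+$
\[
m_t=\begin{cases}e^{2\varphi(v_t)}k_t&\text{on }P,\\ e^{2\varphi(d_{C_a})}h&\text{on }V^+\setminus P.\end{cases}
\]
This metric is smooth across $\partial P$ and equals $h$ outside $N_R(C_a)$. It is negatively curved by Lemmas~\ref{lem:shell} and~\ref{lem:decay}. We extend it by invariance to the $H_1$-translates of $V^+$, and by $h$ elsewhere. By the choice of $H_1$, this defines a path of $H_1$-metrics.

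On $V^+$ we have $m_0=e^{2\varphi(d_{C_a})}h$. By Lemma~\ref{lem:decay}, the metrics $e^{2s\varphi(d_{C_a})}h$, extended in the same way, join $h$ to $m_0$ in negative curvature. All these metrics, and all the $m_t$, equal $h$ outside a fixed $H_1$-cocompact set. A large core of $h$ is therefore a core for all of them, and $h\approx_{H_1}m_1$.

\smallskip
\emph{Step 4: removing the conformal factor.}
It remains to prove that $m_1\approx_{H_1}h'$. We now measure distances by $h'$. Since $h=h'$ on $V^+\setminus V^-$, the distances to $V$ for $h$ and $h'$ agree wherever one of them is at most $R$. Define $w=\varphi(d_V)$ on $V^+$, extended by invariance to the $H_1$-translates of $V^+$ and by zero elsewhere. By Lemma~\ref{lem:decay}, the metric $e^{2sw}h'$ is negatively curved for all $s\in[0,1]$.

Let $K$ be the core of $h'$ for $H_1$ given by Lemma~\ref{lem:core}, and put $C=N_\rho(K)$. Then $C\cap V\subset Z$. Since $K$ contains $O$, it meets $V^-$. Lemma~\ref{lem:angle}, applied to $K$ and $V^-$, gives
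\begin{equation}\label{eq:acute}
\langle\nabla d_K,\nabla d_V\rangle>0\qquad\text{on }X\setminus(\Int C\cup\Int V).
\end{equation}
This has two consequences.

First, $\partial_\nu w\geq0$ on $\partial C$, where $\nu$ is the outward normal. The second fundamental form of $\partial C$ for $e^{2sw}h'$ is $e^{sw}(\mathrm{II}+s(\partial_\nu w)h')$, where $\mathrm{II}$ is the one for $h'$. It is thus positive definite, and $(C,e^{2sw}h')$ is a convex pair for all $s\in[0,1]$.

Second, let $x\in C\setminus V$ and let $y$ be the point of $V$ nearest to $x$. Then $y\in C$. Otherwise, by \eqref{eq:acute}, the function $d_K$ would increase along the normal ray from $y$ to $x$, and $x$ would lie outside $C$. Hence $y\in Z\cap\partial V\subset A$.

We claim that
\begin{equation}\label{eq:same}
m_1=e^{2w}h'\quad\text{on }C.
\end{equation}
Outside the translates of $V^+$, both sides equal $h$. By invariance, it is enough to consider $x\in C\cap V^+$. There are three cases.
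\begin{itemize}
\item If $x\in V$, then $x\in Z\subset C_b$. By \eqref{eq:ends}, both sides equal $e^{2\varphi(0)}b$ at $x$.
\item If $0<d_V(x)\leq R$, then $x$ lies on the normal ray from a point $y\in A$. For $x\in P$, we have $k_1=b=h'$ by \eqref{eq:ends} and $v_1=d_V$ by \eqref{eq:tube}. For $x\notin P$, we have $h=h'$ at $x$, and the $h$-distance from $x$ to $C_a$ is $d_V(x)$, because $y\in C_a\subset V$.
\item If $d_V(x)>R$, both conformal factors equal $1$ at $x$, and $h=h'$ there.
\end{itemize}
This proves \eqref{eq:same}. So $C$ is a core of $m_1$. A linear segment of metrics joins the convex pair $(C,m_1)$ to $(C,e^{2w}h')$, and letting $s$ decrease to $0$ joins the latter to $(C,h')$. This proves \eqref{eq:flip} and the proposition.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{Proof of Theorems~\ref{thm:conn} and~\ref{thm:fam}}
The space $\cN(\Sigma)$ is open in the space of symmetric $2$-tensors. Averaging with a partition of unity on $B$, we may therefore assume that the given map is a smooth family $g$. We regard $g$ as a $\Gamma$-metric, and must show that $g\sim_\Gamma g_0$.

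\smallskip
\emph{Walls and chambers.}
Let $G$ be one of the finitely many surface groups of Proposition~\ref{prop:groups}(1). Choose a core $W$ of $g_0$ for $G$, independent of $\beta$, and put $W'=N_1(W)$. Normal rays identify $\partial W$ with the complement of the limit circle of $G$ in $\partial_\infty X$. Hence $X\setminus W$ has two components. Each is bounded by one component of $\partial W$, and accumulates at infinity on one of the two closed discs bounded by the limit circle. Apply Proposition~\ref{prop:wall} to $G$, $g$ and $W'$, obtaining $m$, $\lambda$, $U^-$ and $U$.

By Lemma~\ref{lem:sep}, there is a normal subgroup $\Gamma_0\subset\Gamma$ of finite index such that, for each of these groups $G$, the sets $\gamma U$ and $U$ are disjoint for all $\gamma\in\Gamma_0\setminus G$. The group $\Gamma_0$ has finitely many orbits on the disjoint union of the coset spaces $\Gamma/G$. Call them $I_1,\dots,I_n$.

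Fix $j$, and let $G$ be the group with $I_j\subset\Gamma/G$. By normality, the sets $\eta U$ with $\eta G\in I_j$ are pairwise disjoint. We call the sets $\eta W$ the \emph{$j$-walls}, and the components of the complement of their union the \emph{$j$-chambers}. Let $m_j$ be the $\Gamma_0$-metric equal to $\eta_*m$ on each $\eta U$ and to $g$ elsewhere. Let $\lambda_j$ be the constant $\lambda$ attached to $G$. We obtain two patch systems.
\begin{enumerate}
\item[(a)] The pairs $(\eta U^-,\eta U)$, for $\eta G\in I_j$, form a patch system for $(g,m_j)$. The stabilizer of a patch preserves a $j$-wall.
\item[(b)] For each $j$-chamber $E$, let $D_E$ be obtained from $E$ by removing the interiors of the sets $\eta W'$ with $\eta G\in I_j$. Let $V_E$ be the union of $E$ and all $j$-walls adjacent to it. The pairs $(D_E,V_E)$ form a patch system for $(m_j,\lambda_jg_0)$. The stabilizer of a patch preserves a $j$-chamber.
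\end{enumerate}
Statement (a) follows from Proposition~\ref{prop:wall}. For (b), note that $m_j=\lambda_jg_0$ on each $\eta W'$. Every wall separates $X$, so $\partial V_E$ consists of one boundary component of each adjacent wall, namely the one facing away from $E$. Thus $V_E$ is strictly convex. The stabilizer of $E$ acts cocompactly on $V_E$ because $\Gamma_0\backslash X$ is compact, and $V_E$ does not depend on $\beta$. The remaining conditions are immediate.

\smallskip
\emph{The induction.}
For $0\leq j\leq n$, let $\cH_j$ be the set of quasiconvex subgroups $H\subset\Gamma_0$ such that, for each $l\leq j$, the group $H$ preserves an $l$-wall or an $l$-chamber. We prove by descending induction on $j$ that
\begin{equation}\label{eq:ind}
g\sim_Hg_0\qquad\text{for all }H\in\cH_j.
\end{equation}

Let $H\in\cH_n$, and suppose that $\gamma\in H$ is nontrivial. By Proposition~\ref{prop:groups}(1), the two fixed points of $\gamma$ are separated by the limit circle of an $l$-wall $W_*$, for some $l$. The element $\gamma$ preserves an $l$-wall or an $l$-chamber $Y$, so $Y$ accumulates on both fixed points. But $Y$ either equals $W_*$ or lies in one component of $X\setminus W_*$. This is a contradiction. Hence $H$ is trivial, and \eqref{eq:ind} holds for $j=n$ by Lemma~\ref{lem:equiv}(3).

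Now assume \eqref{eq:ind} for some $j\geq1$, and let $H\in\cH_{j-1}$. Let $H'$ be the intersection of $H$ with the stabilizer of a patch $\eta U$ of system (a). Then $H'\in\cH_j$, so $g\sim_{H'}g_0$. By Lemma~\ref{lem:trunc}, the metric $g_0$ has a core for $H'$ inside $\eta W'$, where $m_j=\lambda_jg_0$. Lemma~\ref{lem:equiv}(2) gives $g_0\approx_{H'}m_j$, hence $g\sim_{H'}m_j$. Proposition~\ref{prop:patch} now shows that
\begin{equation}\label{eq:half}
g\sim_Hm_j\qquad\text{for all }H\in\cH_{j-1}.
\end{equation}

Next, let $H'$ be the intersection of $H$ with the stabilizer of a patch of system (b). Then $H'\in\cH_j\subset\cH_{j-1}$. By \eqref{eq:half} and the induction hypothesis,
\[
m_j\sim_{H'}g\sim_{H'}g_0\sim_{H'}\lambda_jg_0.
\]
Proposition~\ref{prop:patch} gives $m_j\sim_H\lambda_jg_0$. Together with \eqref{eq:half}, this yields $g\sim_Hg_0$ and completes the induction.

Finally, $\Gamma_0\in\cH_0$. Hence $g\approx_{\Gamma_1}g_0$ for a subgroup $\Gamma_1\subset\Gamma$ of finite index, which is Theorem~\ref{thm:fam} with $\widehat\Sigma=\Gamma_1\backslash X$. The homotopy we obtained is smooth. Taking for $B$ a set with two points gives Theorem~\ref{thm:conn}.\qed

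\subsection{Proof of Corollary~\ref{cor:pinch}}
Let $\mathcal K$ be the set of metrics on $\Sigma$ with curvature in $[-\kappa,-1]$. We first show that the components of $\cN(\Sigma)$ which meet $\mathcal K$ lie in finitely many orbits of the diffeomorphism group.

Belegradek \cite{Bel} proved that, in dimension at least three, closed manifolds with a given fundamental group and given negative curvature bounds form a precompact class in the Lipschitz topology. In particular, the metrics in $\mathcal K$ have diameter bounded above and volume bounded below. By Cheeger--Gromov compactness \cite{GW88}, every sequence in $\mathcal K$ has a subsequence $(g_p)$ which converges in $C^1$ after pulling back by diffeomorphisms.

In a fixed atlas, the $(0,4)$ curvature tensor $\mathrm{Rm}$ is the sum of two terms. One is linear with constant coefficients in the second derivatives of the metric. The other is a continuous function of the metric and its first derivatives. Hence, uniformly in $t\in[0,1]$,
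\[
\mathrm{Rm}\big((1-t)g_p+tg_q\big)=(1-t)\,\mathrm{Rm}(g_p)+t\,\mathrm{Rm}(g_q)+o(1)\qquad\text{as }p,q\to\infty.
\]
Since $g_p$ and $g_q$ have curvature at most $-1$, the segment between them lies in $\cN(\Sigma)$ for large $p$ and $q$. This proves the finiteness.

Choose one metric for each of these orbits and apply Theorem~\ref{thm:conn} to join it to $g_0$ in a finite cover. Let $\widehat\Sigma$ be a finite characteristic cover dominating all these covers. Every diffeomorphism of $\Sigma$ lifts to $\widehat\Sigma$. Therefore the lift of any $g\in\mathcal K$ is joined in $\cN(\widehat\Sigma)$ to the lift of $\psi^*g_0$, for some diffeomorphism $\psi$ of $\Sigma$. The space of hyperbolic metrics on $\Sigma$ is path connected \cite[Theorem 0.1]{GMT}, so $\widehat g$ lies in the component of $\widehat g_0$.\qed

\end{document}
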